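# A Paley–Wiener theorem for compact CMC surfaces of higher genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which holomorphic curves in the SL(2,ℂ) character variety come from compact constant mean curvature (CMC) surfaces of genus $g\ge2$. No symmetry is assumed, and umbilics may have any order. The answer is a finite list of explicit conditions on traces. The main step is a converse to the WKB method: the asymptotics of finitely many traces force a family of representations to be the monodromy of a family of connections with a simple pole in the spectral parameter.

## 1. Introduction

### 1.1 Setting and known results

Let $X$ be a compact Riemann surface of genus $g\geq2$, with canonical bundle $K$ and fundamental group $\Gamma$. An *associated family* is a family of flat connections
$$\nabla^\lambda=\nabla+\lambda^{-1}\Phi-\lambda\Phi^*,\qquad\lambda\in\mathbb C^*,\tag{1}$$
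on a Hermitian rank 2 bundle, where $\nabla$ is special unitary and $\Phi$ is a nowhere vanishing nilpotent $(1,0)$-form. By Hitchin [Hi] and Bobenko [Bo], conformal CMC immersions $X\to S^3$ correspond to associated families that are trivial at two *Sym points* $\lambda_1\ne\lambda_2\in S^1$. The mean curvature is $i(\lambda_1+\lambda_2)/(\lambda_1-\lambda_2)$; see [HHS1, Theorem 1.1].

Write $\ker\Phi=S^{-1}$, so that the bundle splits orthogonally as $S^{-1}\oplus S$. Then $\Phi$ is an isomorphism $a:S\to S^{-1}K$, so $S$ is a spin bundle. Let $b:S^{-1}\to SK$ be the second fundamental form of $S^{-1}$. The holomorphic quadratic differential $Q=ab$ is a constant multiple of the Hopf differential, and $Q\neq0$ because $g\ge2$. We call $(Q,S)$ the *type* of the family.

The *character* of the family is $\chi_\lambda(\gamma)$, the trace of the monodromy of $\nabla^\lambda$ along $\gamma$. A *holomorphic family of characters* is any family of characters $\chi_\lambda$ of representations $\Gamma\to\mathrm{SL}(2,\mathbb C)$ such that each $\lambda\mapsto\chi_\lambda(\gamma)$ is holomorphic. The problem is to decide which of these come from surfaces. Hitchin [Hi] solved it for tori. For $g\geq2$, the best results I know are the following.

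* S. Heller [He1, Theorems 5 and 8] solved it for genus 2 surfaces with the Lawson symmetries. L. Heller, S. Heller and Schmitt [HHS1, HHS2] extended this to $(k,l)$-symmetric surfaces. In these results the reality condition is implicit, being given by the Narasimhan–Seshadri section.
* Without symmetry there is the lifting theorem [HHS1, Theorem 1.2], based on [He1, Theorems 6 and 8]. A family that is unitary on $S^1$ and trivial at two points of $S^1$ comes from a possibly branched CMC surface, *provided* that near $\lambda=0$ it lifts to connections with a simple pole and nilpotent $(1,0)$ residue. The theorem gives no criterion for this lift to exist. The introduction of [He1] notes that the behaviour at $\lambda=0$ seems difficult to determine in the character variety.
* For simple umbilics, the character determines $(X,Q)$ locally in Teichmüller space [He2].

Asymptotics of monodromy for *given* connections are well studied. See [GMN], [He2] and Mochizuki's appendix to [BDHH], and see [Ac, LTW] for paths through zeros. Kuwagaki [Ku] proves a sectorial Riemann–Hilbert correspondence with a parameter, whose input is a sheaf quantization. I know of no earlier result deducing a simple pole from conditions on traces when $g\geq2$.

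### 1.2 Flat geometry

Fix a holomorphic quadratic differential $Q\ne0$ with zero set $Z$, and put $n_x=2+\operatorname{ord}_xQ$. The flat metric $|Q|$ has cone angle $n_x\pi$ at $x$. A *polygon* is a path made of finitely many straight edges with no zeros in their interiors. Its *height* is
$$h_\lambda(c)=\int_c\big|\operatorname{Re}\sqrt{Q/\lambda}\big|.$$
For $\gamma\in\Gamma$, let $h_\lambda(\gamma)$ be the infimum of heights in its free homotopy class. Geodesics of $|Q|$ minimize every $h_\lambda$, both in free homotopy classes and with fixed endpoints [St, §24].

At $x$ there are $n_x$ directions of height zero. They cut a neighbourhood of $x$ into $n_x$ open *wedges*. A polygon is *$\lambda$-transverse* if every edge has positive height and consecutive edges lie in different wedges at their common vertex. A closed geodesic with no edge of height zero is transverse.

For a closed $\lambda$-transverse polygon $c$ we define three quantities.

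* $I_\lambda(c)=\int_c\sqrt{Q/\lambda}$, where on each edge we take the root with positive real part. It is locally holomorphic in $\lambda$, with real part $h_\lambda(c)$.
* At the $i$-th vertex, which has $n_i$ wedges, $\kappa_i\in\{1,\dots,n_i-1\}$ is the number of counterclockwise steps from the wedge of the incoming edge to the wedge of the outgoing edge.
* Round off each corner of $c$, turning by an angle in $(-\pi,\pi)$ in a holomorphic chart. Put $\varepsilon_S(c)=1$ if the velocity of the resulting loop has a continuous square root in $S^{-1}$, and $\varepsilon_S(c)=-1$ otherwise.

### 1.3 New results

**Theorem 1.** *Let $Q\neq0$ be a holomorphic quadratic differential and $S$ a spin bundle on $X$. A holomorphic family of characters $\chi$ on $\mathbb C^*$ is the character of an associated family of type $(Q,S)$ if and only if the following conditions hold.*

**(A)** *For every $\gamma\in\Gamma$, $\ \chi_\lambda(\gamma)=O(e^{h_\lambda(\gamma)})$ as $\lambda\to0$.*

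**(B)** *For every $\lambda\in S^1$ and every closed $\lambda$-transverse polygon $c$,*
$$\lim_{r\downarrow0}e^{-I_{r\lambda}(c)}\chi_{r\lambda}(c)=\varepsilon_S(c)\prod_i\frac{\sin(\pi\kappa_i/n_i)}{\sin(\pi/n_i)}.$$

**(C)** *For every $\gamma\in\Gamma$, $\ \chi_\lambda(\gamma)\in[-2,2]$ for all $\lambda\in S^1$.*

*Moreover, it suffices to check (A) and (C) for finitely many $\gamma$, and (B) for finitely many pairs $(\lambda,c)$. These finite lists depend only on $(X,Q)$.*

**Corollary 2.** *The characters of conformal CMC immersions $X\to S^3$ of type $(Q,S)$ with Sym points $\lambda_1,\lambda_2$ are exactly the families satisfying (A), (B), (C) and $\chi_{\lambda_1}=\chi_{\lambda_2}=2$ on generators of $\Gamma$.*

*For immersions into $\mathbb R^3$ with mean curvature $1$, replace the last condition by $\chi_\lambda=2+O((\lambda-1)^4)$ on generators.*

This removes the restrictions on genus and symmetry in [He1, HHS2], and the reality condition is now explicit. It also replaces the lifting hypothesis of [HHS1] by a necessary and sufficient test on traces. It is a characterization; I do not construct new surfaces here.

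**Corollary 3.** *The character of an associated family on a marked surface of genus $g\geq2$ determines $(X,Q,S)$ up to isotopy.*

This makes the result of [He2] global and removes its hypothesis on umbilics.

The core of the paper is a statement near $\lambda=0$. A *normal family* is a holomorphic family of flat $\mathrm{SL}(2,\mathbb C)$-connections on a sum of line bundles $L\oplus L^{-1}$, defined for small $t\neq0$, of the form
$$D^t=D-t^{-1}\varphi+O(t),\qquad\varphi=\begin{pmatrix}0&a\\b&0\end{pmatrix},\qquad ab=Q.$$
We require that $\varphi$ has type $(1,0)$, that the diagonal part of $D^t$ is even in $t$, and that the off-diagonal part is odd. Flatness makes $a$ and $b$ holomorphic. The character depends only on $\lambda=t^2$.

Multiplying the upper right entry of (1) by $-t$ and the lower left entry by $-1/t$ gives a normal family with the same character. It has $L=S^{-1}$, and $a$ vanishes nowhere.

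**Theorem 4.** *Let $\chi$ be a holomorphic family of characters on a punctured disc. Suppose that (A) holds and that the limits in (B) exist and are nonzero. Finite lists depending only on $(X,Q)$ suffice. Then, for small $\lambda$, $\chi_\lambda$ is irreducible and is the character of a normal family with $ab=Q$.*

The proof builds norms on the flat bundles by the minimal vector method of Kempf and Ness. It then recovers from the monodromy the recessive lines, which are the "small flat sections" of [GMN]. These are glued in the manner of Malgrange and Sibuya, after a blow-up that deals with the zeros of $Q$.

## 2. Three lemmas

Fix $\lambda$. Let $\Sigma\to X\setminus Z$ be the double cover on which $\omega=\sqrt{Q/\lambda}$ is defined. Call a polygon in $\Sigma$ *positive* if $\operatorname{Re}\omega>0$ along it. Positive polygons project to transverse ones. The first lemma is a form of Calabi's transitivity property.

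**Lemma 5.** *(i) Any two points of a component of $\Sigma$ are joined by a positive polygon. The positive loops at a point generate the fundamental group of its component.*

*(ii) Let $e,e'$ be edges of positive height, with $e$ ending and $e'$ beginning outside $Z$. Then some transverse polygon begins with $e$ and ends with $e'$.*

*Proof.* (i) Take a chart $(-4r,4r)^2$ in which $\omega$ is the standard form, and points $x,y\in(-r,r)^2$. The horizontal flow preserves a finite measure. By Poincaré recurrence, some trajectory starting in $(2r,3r)\times(-r,r)$ leaves the chart and later returns to that rectangle. Just before returning, it crosses $(-3r,-2r)\times(-r,r)$. Adding two segments gives a positive polygon from $x$ to $y$. Connectedness now gives the first claim.

For each point $x$ choose positive polygons $u_x$ from the base point to $x$ and $u_x'$ back. For a positive edge $e$ from $x$ to $y$,
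$$u_xeu_y^{-1}=(u_xeu'_y)(u_yu'_y)^{-1}.$$
Every loop is homotopic to a product of positive edges and their inverses. This proves the second claim.

(ii) If the positive lifts of $e$ and $e'$ lie in one component, use (i). Otherwise $Q$ is a square, and $n_p\ge4$ at a zero $p$. Passing through $p$ from wedge $k$ to wedge $k+2$ switches the component, in either direction according to the parity of $k$. Insert such a passage. ∎

**Lemma 6.** *Given $d$ and $r$, there is a finite set of words with the following property. If their traces are bounded on a set of $r$-tuples of $d\times d$ matrices, then each tuple in the set can be conjugated into one fixed bounded set.*

*Proof.* By Hilbert's basis theorem, choose finitely many nonempty words whose traces vanish only when the traces of all nonempty words vanish. In the closure of each conjugacy class take a tuple of least norm.

Suppose these tuples are unbounded. Rescale them to norm 1 and take a limit $B$. Then $B$ has least norm in its conjugacy class, and all words in $B$ are nilpotent. By Levitzki's theorem $B$ is simultaneously strictly triangular. So it has conjugates of arbitrarily small norm, a contradiction. ∎

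**Lemma 7.** *A holomorphic family of characters on $\mathbb C^*$ or a punctured disc which is irreducible somewhere is the character of a holomorphic family of representations.*

*Proof.* Let $\mathcal O\subset\mathcal M$ be the holomorphic and meromorphic functions on the domain. By generic irreducibility, the quotient of $\mathcal M[\Gamma]$ by the kernel of the form $\chi(uv)$ is a quaternion algebra $(p,q)$ over $\mathcal M$ with reduced trace $\chi$.

This algebra splits. To see this, suppose $p$ is not a square. Weierstrass's theorem on the double cover defined by $\sqrt p$ shows that $q$ is a norm times a unit of $\mathcal O$. Units are squares up to a power of $\lambda$, so we may take $q\in\{1,\lambda\}$. If $q=\lambda$, the same argument reduces $p$ to $1$ or $\lambda$. Finally, $(\lambda,\lambda)=(\lambda,-1)$ splits.

We obtain $\rho:\Gamma\to\mathrm{SL}(2,\mathcal M)$. By the Cayley–Hamilton identities, $\mathcal O[\rho(\Gamma)]$ is spanned over $\mathcal O$ by ordered products of distinct generators. So $\mathcal O[\rho(\Gamma)]\mathcal O^2$ is a finitely generated, torsion-free, invariant module. It is free because $\mathcal O$ is a Bézout domain. In a basis of this module, $\rho$ is holomorphic. ∎

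## 3. The direct problem

Consider a normal family and a closed transverse polygon $c$. On each edge let $\omega$ be the root of $Q$ with $\operatorname{Re}(\omega/t)>0$. Choose a frame $\ell$ of $L$ along the open edge with $\omega\ell^2=a$; it is unique up to sign.

At each vertex, continue $\ell$ counterclockwise around the vertex to the outgoing edge and multiply it by $i^{\kappa-1}$. This gives a frame of the same kind on that edge. After one circuit, $\ell$ has been multiplied by a sign, which we call $\varepsilon_a(c)$.

**Proposition 8.** *The character of a normal family satisfies (A). The limit in (B) exists and equals*
$$\varepsilon_a(c)\prod_i\frac{\sin\kappa_i\vartheta_i}{\sin\vartheta_i},\qquad\vartheta_i=\frac{\pi(j_i+1)}{n_i},\tag{2}$$
*where $j_i$ is the order of $a$ at the $i$-th vertex. If $L=S^{-1}$ and $a$ vanishes nowhere, then (B) holds.*

*Proof.* Put
$$\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad J=i\sigma_3,\quad e_\pm=\tfrac1{\sqrt2}\binom1{\pm1},\quad\Pi=e_+e_+^T.$$
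A frame $\ell$ of $L$ gives the frame $(\ell,\ell^{-1})$ of the bundle. If $\omega\ell^2=a$, then $\varphi$ has matrix $\omega\sigma_1$ in this frame.

Inserting vertices inside edges does not change (2). So we may assume that each edge is the union of two radial segments, lying in discs about its endpoints on which $Q=(dz^{n/2})^2$.

*One radial segment.* Consider such a segment from a vertex $x$ to a point $y$. Put $m=n-2$, $j=\operatorname{ord}_xa$ and $\alpha=(2j-m)/4$. Choose a holomorphic frame $\ell_0$ with $a=\frac n2z^jdz\,\ell_0^2$. Write
$$t=\tau^{n/2},\qquad w=z/\tau,\qquad\zeta=w^{n/2}.$$
We use the *inner frame* $\tau^\alpha\ell_0$ and the *outer frame* $z^\alpha\ell_0$.

In the inner frame, the equation for parallel sections converges as $t\to0$, uniformly for bounded $w$, to
$$\frac{d\psi}{dw}=\frac n2\begin{pmatrix}0&w^j\\w^{m-j}&0\end{pmatrix}\psi.\tag{3}$$
In the outer frame, along the segment, it is
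$$\frac{d\psi}{d\zeta}=\Big(\sigma_1+\frac f\zeta\sigma_3+B\Big)\psi.$$
Here $f$ is a smooth function of $z$, independent of $t$. For $|w|\ge1$ we have $B\,d\zeta=O(|t||z|^{-m/2})\,dz=O(\tau)\,dz$.

Substitute $\psi=\exp(-f\sigma_1\sigma_3/2\zeta)\tilde\psi$. This removes the term $f\sigma_3/\zeta$. On $|\zeta|\geq\Lambda\geq1$, the remaining perturbation of $\sigma_1$ has $L^1$ norm $O(\Lambda^{-1}+|\tau|)$. By Gronwall's inequality, transport from $|\zeta|=\Lambda$ to $y$ is
$$e^{\sigma_1\Delta\zeta}+O\big((\Lambda^{-1}+|\tau|)e^{|\operatorname{Re}\Delta\zeta|}\big),\tag{4}$$
where $\Delta\zeta$ is the increment of $\zeta$. This estimate is uniform in $\arg t$. Take $\Lambda=1$ and multiply the estimates along a closed geodesic. This proves (A).

*The model equation.* Wedge $k$ is $|\arg w-2\pi k/n|<\pi/n$. Put $\zeta_k=(-1)^k\zeta$. By the classical theory of irregular singular points [Wa], equation (3) has a solution $v_0$ whose outer coordinates are $e^{-\zeta}(e_-+o(1))$ as $w\to\infty$ in the closed wedge $0$.

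The operator $(T\psi)(w)=e^{i\vartheta\sigma_3}\psi(e^{-2\pi i/n}w)$, with $\vartheta=\pi(j+1)/n$, acts on solutions of (3). Evaluation at $w=0$ shows that $T+T^{-1}=2\cos\vartheta$. The solution $v_k=T^kv_0$ has outer coordinates $J^ke^{-\zeta_k}(e_-+o(1))$ in the closed wedge $k$.

Evaluating on the ray $\arg w=\pi/n$ gives $v_0\wedge v_1=i$. The recurrence $v_{k+1}+v_{k-1}=2\cos\vartheta\,v_k$ then gives
$$v_0\wedge v_\kappa=i\,\frac{\sin\kappa\vartheta}{\sin\vartheta}.$$

*The limit.* Fix $\arg t$, and suppose the segment lies in wedge $k$. Use the inner frame at $x$ and $i^k$ times the outer frame at $y$. We claim that $e^{-\zeta_k(y)}$ times the transport from $x$ to $y$ converges to
$$u\longmapsto(v_k(0)\wedge u)\,e_+.$$
Indeed, in (4) let first $t\to0$ and then $\Lambda\to\infty$. The normalized factor (4) tends to $\Pi$. The normalized model transport stays bounded, by the same estimate. The claim follows because $\Pi u=(e_-\wedge u)e_+$ and the wedge product with $v_k$ is constant along solutions of (3).

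Transport in the opposite direction is given by the adjugate matrix. Suppose the incoming edge lies in wedge $0$, and use $i$ times the outer frame on it. Then the normalized transport towards $x$ converges to $u\mapsto i(e_+^Tu)v_0(0)$. The normalized passage through the vertex therefore converges to
$$i(v_\kappa\wedge v_0)\Pi=\frac{\sin\kappa\vartheta}{\sin\vartheta}\,\Pi.$$
The incoming and outgoing frames are related as in the definition of $\varepsilon_a$. Multiplying over all vertices and taking the trace gives (2).

*The sign.* Suppose $L=S^{-1}$ and $a=1$. Then $t\ell^2=t/\omega$ is a tangent vector making an acute angle with the edge. Let $\beta\in(0,2\pi)$ be the counterclockwise angle from the incoming to the outgoing edge at a vertex, measured in the coordinate $z$.

The velocity turns by $\beta-\pi$, while our rule turns $t\ell^2$ by $\pi(\kappa-1)-m\beta/2$. The difference is $n\beta/2-\pi\kappa$, which is exactly the change in the acute angle. Hence $\varepsilon_a=\varepsilon_S$. ∎

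The particular constants in (B) exclude branch points.

**Proposition 9.** *Suppose the character of a normal family satisfies (B) for a certain finite list of polygons depending only on $(X,Q)$. Then, after possibly interchanging the two summands, $a$ vanishes nowhere and $L\cong S^{-1}$.*

*Proof.* Take $\lambda=1$. Let $\epsilon,o:\pi_1(X\setminus Z)\to\{\pm1\}$ be the monodromies of $\sqrt a$, viewed as a section of $LS$, and of $\sqrt Q$. The last part of the preceding proof gives
$$\varepsilon_a(c)=\varepsilon_S(c)\,\epsilon(c'),$$
where $c'$ is $c$ pushed counterclockwise around its vertices.

By Lemma 5(i), finitely many transverse loops avoiding $Z$ generate $\ker o$. Comparing (2) with (B) on these loops gives $\epsilon\in\{1,o\}$. Interchanging the summands replaces $\epsilon$ by $\epsilon o$, and $j_p$ by $n_p-2-j_p$. So we may assume $\epsilon=1$.

For $p\in Z$ put
$$r_p=\frac{\cos(\pi(j_p+1)/n_p)}{\cos(\pi/n_p)}\in[-1,1].$$
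It equals $1$ only if $j_p=0$, and $-1$ only if $j_p=n_p-2$.

If $o\neq1$, Lemma 5 gives a closed transverse polygon that meets $Z$ just once, at $p$, with $\kappa=2$. Hence $r_p=1$.

If $o=1$, then for any $p,p'\in Z$ it gives one that meets $Z$ just twice, at $p$ and $p'$, with $\kappa=2$ each time. Hence $r_pr_{p'}=1$. So either all $r_p$ are $1$ or all are $-1$. In the second case interchange the summands, which preserves $\epsilon=1$.

Thus $a$ vanishes nowhere. Since $\epsilon=1$, the section $\sqrt a$ trivializes $LS$. ∎

## 4. The inverse problem: proof of Theorem 4

For each $\lambda$, choose any flat $\mathrm{SL}(2,\mathbb C)$-bundle $V^\lambda$ with character $\chi_\lambda$. Write $P_c$ for its parallel transport along $c$. All estimates are for $\lambda\to0$. Their constants may depend on the points and paths involved.

### Step 1. A finite set of geometric data

For $x\in X$, let $R_x$ be half the radius of the largest ball about $x$ that is isometric to a ball about the apex of a Euclidean cone. Let $U_x$ be the ball of radius $R_x/4$.

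Every point can be reached from a zero by a chain $x_0,x_1,\dots$ with $x_{i+1}\in U_{x_i}\setminus\{x_i\}$. Indeed, $R_x$ is locally bounded below on $X\setminus Z$, so the reachable points form a nonempty open and closed subset of $X\setminus Z$. Choose a finite set of *centres*, containing $Z$, such that the $U_x$ cover $X$ and each centre is reached from a zero by a chain of centres.

Fix a centre $x$, put $R=R_x$, and let $\lambda_0\in S^1$. Let $e_k$ be the radius of length $R$ bisecting the $k$-th wedge for $\lambda_0$, and let $b_k$ be its endpoint. For $k\neq k'$, Lemma 5 gives a closed transverse polygon $c_{kk'}$ which leaves $x$ along $e_k$ and returns along $e_{k'}$.

Choose an open sector $\Omega$ about $\lambda_0$ so narrow that the following hold on its closure:

* all $c_{kk'}$ are transverse;
* $h_\lambda(e_k)\geq0.9R|\lambda|^{-1/2}$;
* $b_k$ is within $R/10$ of the endpoint of the corresponding bisecting radius for $\lambda$.

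For each centre, keep finitely many such sectors covering $\mathbb C^*$.

Let $c=c_{kk'}$. By (A), the function $e^{-I_\lambda(c)}\chi_\lambda(c)$ is bounded on a slightly larger sector. It has a nonzero limit along the ray through $\lambda_0$. By Montel's theorem it has the same limit uniformly in $\Omega$. Hence
$$|\chi_\lambda(c)|\ge C^{-1}e^{h_\lambda(c)}\quad\text{in }\Omega.\tag{5}$$

Let $\mathcal P$ be the set of all centres and all points $b_k$. Let $R_*$ be the largest $R_x$ among the centres. Let $\mathcal C$ be the finite set consisting of the following paths and their reverses:

* the polygons $c_{kk'}$, and these polygons with the first or the last edge deleted;
* all geodesic arcs of length at most $4R_*$ between points of $\mathcal P$.

### Step 2. Norms

Call a Hermitian norm on a fibre of $V^\lambda$ *unimodular* if the volume form has norm 1. We claim that there are unimodular norms $|\cdot|_y$ on all fibres $V^\lambda_y$ such that
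$$\|P_c^{\pm1}\|=O(e^{h_\lambda(c)})\tag{6}$$
whenever $c\in\mathcal C$, or $c$ is a geodesic arc of length at most $2R_*$ with an endpoint in $\mathcal P$. No regularity in $y$ or $\lambda$ is claimed.

For $c\in\mathcal C$, regard $e^{-h_\lambda(c)}P_c$ as an operator on $\bigoplus_{x\in\mathcal P}V^\lambda_x$, zero on the other summands. The trace of a word in these operators is either zero or $e^{-h_\lambda(c')}\chi_\lambda(c')$ for a closed path $c'$. It is bounded by (A).

Lemma 6 therefore gives Hermitian norms for which all these operators are bounded. Restrict the norms to the summands and rescale them to be unimodular. Rescaling does not change $\|P_c\|\,\|P_c^{-1}\|$, and for unimodular norms the two factors are equal. This proves (6) for $c\in\mathcal C$.

For $y\notin\mathcal P$ put
$$|v|_y^2=\sum_ce^{-2h_\lambda(c)}|P_cv|^2,$$
summing over the geodesic arcs $c$ of length at most $2R_*$ from $y$ to $\mathcal P$. Clearly $\|P_c\|\le e^{h_\lambda(c)}$. For two such arcs $c,c'$, the geodesic homotopic to $c^{-1}c'$ belongs to $\mathcal C$ and has height at most $h_\lambda(c)+h_\lambda(c')$. Hence $\|P_c^{-1}\|=O(e^{h_\lambda(c)})$. Rescale as before.

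The hypotheses of Theorem 4 will not be used again. We have used only finitely many of them, chosen in terms of $(X,Q)$.

### Step 3. Recessive lines

Write $\lambda=t^2$. Fix a centre $x$ and one of its sectors $\Omega$. Identify vectors in $V^\lambda_x$ with flat sections on the closed ball of radius $R$. On wedge $k$, let $\zeta_k$ be the primitive of $\sqrt{Q/\lambda}$ which vanishes at $x$ and has positive real part.

Call a family of lines in $V^\lambda_x$, $\lambda\in\Omega$, *$k$-recessive* if its unit vectors satisfy
$$|v|_{b_k}=O(e^{-h_\lambda(e_k)}).$$
Let $v,v'$ be unit vectors in two such families, for the same wedge and for the same or overlapping sectors. The two points $b_k$ are joined in the ball by a segment of length at most $R/5$. By (6),
$$|v\wedge v'|\le|v|_{b_k}|v'|_{b_k}=O(e^{-3R/(2|t|)}).\tag{7}$$

Let $c=c_{kk'}$. By (5) and (6), the eigenvalues of $P_c$ have size comparable to $e^{\pm h_\lambda(c)}$, and its spectral projectors are bounded. Write $c$ as $e_k$ followed by $c'$. If $v$ is a unit eigenvector for the small eigenvalue, then
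$$|v|_{b_k}=|P_{c'}^{-1}P_cv|=O(e^{h_\lambda(c')-h_\lambda(c)})=O(e^{-h_\lambda(e_k)}).$$
So this eigenline is $k$-recessive. Reversing $c$ shows that the other eigenline is $k'$-recessive.

For each $k$, choose one such $k$-recessive eigenline $l_k^\Omega$. These lines have three properties.

1. For $k\ne k'$, the angle between $l_k^\Omega$ and $l_{k'}^\Omega$ is bounded below.
2. On overlaps, the angle between $l_k^\Omega$ and $l_k^{\Omega'}$ is $O(e^{-3R/(2|t|)})$.
3. Fix $y\in U_x\setminus\{x\}$. Whenever $y$ lies in the closed wedge $k$, unit vectors $v\in l_k^\Omega$ satisfy $|v|_y=O(e^{-\operatorname{Re}\zeta_k(y)})$.

The first two follow from (7) and the bound on the projectors. For the third, apply (6) to the segment from $b_k$ to $y$, whose height is $\operatorname{Re}\zeta_k(b_k)-\operatorname{Re}\zeta_k(y)$.

At a zero there are at least three wedges. By (7) and property 1, the transports along $c_{01},c_{12},c_{02}$ have no common eigenline. Thus $\chi_\lambda$ is irreducible for small $\lambda$, and it determines $V^\lambda$ up to isomorphism. By Lemma 7, we may now assume that $V^\lambda$ depends holomorphically on $\lambda$. The lines $l_k^\Omega$ are then holomorphic too.

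### Step 4. Bounded holomorphic frames at the zeros

Choose $N$ divisible by $4n_x$ for every $x$, and put $\lambda=s^N$ and $t=s^{N/2}$. Let $\Delta$ be a small $s$-disc, shrunk as needed, and $\Delta^*=\Delta\setminus\{0\}$. The $V^\lambda$ form a holomorphic bundle $\mathcal V$ on $X\times\Delta^*$, with a holomorphic connection along $X$.

At a centre $x$ with $n=n_x$, choose a coordinate $z$ with $Q=(dz^{n/2})^2$. Put $M=N/n$, $\tau=s^M$ and $w=z/\tau$. Wedge $k$ is now $|\arg w-2\pi k/n|<\pi/n$, which labels the wedges consistently over $\Delta^*$. We pull the sectors back to $\Delta^*$.

Call a point $x$ *good* if $\mathcal V|_{\{x\}\times\Delta^*}$ has a holomorphic frame of determinant 1 that is bounded in $|\cdot|_x$.

*Every zero is good.* On each sector there is a frame $(f_0,f_1)$ of determinant 1, unique up to sign, with
$$f_0\in l_0^\Omega,\qquad f_1\in l_1^\Omega,\qquad f_0+f_1\in l_2^\Omega.$$
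It is holomorphic, and it is bounded by property 1. By property 2, the transition matrices between these frames are $\pm1+O(e^{-3R/(2|t|)})$. The cocycle of signs is pulled back from the punctured $\tau$-disc by a cover of even degree. So we may take all signs to be positive.

Patch the frames with a partition of unity in $\arg s$. This gives a smooth bounded frame $F$ with $\det F\to1$. By Cauchy's estimates, $F^{-1}\bar\partial F$ extends smoothly by zero to $s=0$. Hence there is a smooth invertible matrix function $h$ on $\Delta$ such that $Fh$ is holomorphic. Divide $Fh$ by a square root of its determinant.

### Step 5. Local extension across $s=0$

We shall use the following observation. A holomorphic function on $U\times\Delta^*$ extends to $U\times\Delta$ if it is bounded as $s\to0$ at each fixed point of a dense subset of $U$. Indeed, its negative Laurent coefficients vanish.

**Proposition 10.** *Let $x$ be a good centre. Then $\mathcal V$ has a holomorphic frame $F_x$ of determinant 1 on $U_x\times\Delta^*$ with these properties.*

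*(i) For each fixed $y\in U_x\setminus\{x\}$, the frame $F_x(y,\cdot)$ is bounded in $|\cdot|_y$.*

*(ii) The connection matrix in this frame, multiplied by $t$, extends holomorphically to $s=0$, where its determinant is $-Q$.*

*Proof.* Use a bounded holomorphic frame at $x$ and parallel transport to identify $\mathcal V$ over $U_x\times\Delta^*$ with the trivial bundle $\mathbb C^2$, with trivial connection.

**(a) Smoothing the lines.** Call a smooth function $f$ on $\Delta$ *almost holomorphic* if $\partial_{\bar s}f$ and all its derivatives are $O(e^{-R/|t|})$. Holomorphic functions of almost holomorphic functions are almost holomorphic.

Suppose bounded holomorphic functions $f_\Omega$ on our sectors differ by $O(e^{-3R/(2|t|)})$ on overlaps. Patch them to a function $f$ with a partition of unity in $\arg s$. Cauchy's estimates show that $\partial_{\bar s}f$ and its derivatives are $O(e^{-R/|t|})$. Subtract a smooth solution $h$ of $\partial_{\bar s}h=\partial_{\bar s}f$ on $\Delta$. The difference is bounded and holomorphic on $\Delta^*$, so it extends to $0$. Thus $f$ is almost holomorphic.

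Apply this to the projectors onto $l_k^\Omega$ along $l_{k+1}^\Omega$. It follows that $l_k^\Omega$ has a limit at $s=0$ that is independent of $\Omega$. Apply it again to an affine coordinate on $\mathbb P^1$ near that limit. We obtain almost holomorphic vectors $u_k(s)$, $k\in\mathbb Z/n$, within $O(e^{-R/|t|})$ of $l_k^\Omega$. The determinants $d_k=u_k\wedge u_{k+1}$ vanish nowhere on $\Delta$.

Define multiples $v_k$ of $u_k$, for $k\in\mathbb Z$, by
$$v_0=u_0,\qquad v_0\wedge v_1=1,\qquad v_{k+1}-v_{k-1}\in\mathbb Cv_k.$$
The last rule sends $u_{k-1}$ to $-(d_{k-1}/d_k)u_{k+1}$. Since $4$ divides $N$,
$$v_{k+N}=\mu^{(-1)^k}v_k,\qquad\mu=\prod_{k=0}^{N-1}d_k^{(-1)^k}.$$

We claim that $\mu(0)=1$. If $n$ is odd, the factors cancel and $\mu=1$. If $n$ is even, then $\mu=\mu_1^M$, where $\mu_1$ is the same product over $0\le k<n$. This is a projective invariant of the lines $\mathbb Cu_k$. Replacing $s$ by $e^{2\pi i/N}s$ fixes $\lambda$ and shifts the labels by one. So it inverts $\mu_1$, up to $o(1)$. Hence $\mu_1(0)=\pm1$, which proves the claim.

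Write $\mu=e^{2\pi i\nu}$, with $\nu$ almost holomorphic and $\nu(0)=0$.

**(b) A smooth frame.** Put
$$z=\xi^M,\qquad\eta=\xi/s,\qquad\zeta=\eta^{N/2},\qquad\theta=\frac N{2\pi}\arg\eta.$$
Then wedge $k$ is $|\theta-k|<\frac12$, and $\zeta_k=(-1)^k\zeta$. We use this formula for $\zeta_k$ outside wedge $k$ as well.

Define $G(\theta,s)\in\mathrm{SL}(2,\mathbb C)$ as follows.

* For $k+\frac14\le\theta\le k+\frac34$, its columns are $v_k$ and $v_{k+1}$, with the even index first.
* For $|\theta-k|\leq\frac14$, keep the column $v_k$. Move the other column from $v_{k-1}$ to $v_{k+1}$ through convex combinations, using one fixed smooth step function of $\theta-k$.

Then $G(\theta+N,s)=G(\theta,s)\operatorname{diag}(\mu,\mu^{-1})$. Consequently
$$E=G(\theta,s)\operatorname{diag}\big(e^{\zeta}\eta^{-\nu},\,e^{-\zeta}\eta^{\nu}\big)$$
is a single-valued smooth function of $(\eta,s)$ for $1<|\eta|<\infty$, with determinant 1. In estimates we may take $\theta$ bounded.

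For fixed $\xi\ne0$, lying over $y$, the frame $E(\xi/s,s)$ is bounded in $|\cdot|_y$. To see this, note first that $\nu\log\eta=O(|s|\log(1/|s|))$. So it suffices to bound $e^{\zeta_k}v_k$ for $|\theta-k|\le\frac54$.

If $|\theta-k|\geq\frac12$, then $\operatorname{Re}\zeta_k\le0$, and (6) for the radial segment gives the bound. If $|\theta-k|\le\frac12$, property 3 gives it. The smoothing error contributes $O(e^{2|\zeta|-R/|t|})$, which is bounded because on $U_x$
$$|\zeta|\le\frac R{4|t|}.\tag{8}$$

**(c) A holomorphic bundle on a blow-up.** Let $\tilde U$ be the $\xi$-disc over $U_x$, and let $Y$ be the blow-up of $\tilde U\times\Delta$ at the origin. Then $\eta:Y\to\mathbb P^1$ is holomorphic. The curve $\{\eta=\infty\}$ is the strict transform of $\{s=0\}$, and $(\xi,1/\eta)$ are coordinates near it.

Define a smooth bundle $\mathcal F$ on $Y$ to be $\mathbb C^2$ where $\eta\neq\infty$, and declare $E$ to be a smooth frame on $\{1<|\eta|\le\infty\}$.

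We show that the standard $\bar\partial$-operator extends smoothly to $\mathcal F$. Its matrix $E^{-1}\bar\partial E$ has two kinds of terms.

* Differentiating in $\theta$ contributes only where $|\theta-k|\le\frac14$ for some $k$. Since $v_{k+1}-v_{k-1}\in\mathbb Cv_k$, the contribution is a single off-diagonal entry with the factor $e^{-2\zeta_k}$. In this region $2\operatorname{Re}\zeta_k\ge\sqrt2|\zeta|$.
* Differentiating in $\bar s$ gives terms of size $O(e^{2|\zeta|-R/|t|})$, up to powers of $|\eta|$. By (8) these are $O(e^{-2|\zeta|})$, up to such powers.

Further derivatives in the coordinates $(\xi,1/\eta)$ cost only powers of $|\eta|$. Thus $E^{-1}\bar\partial E$ and all its derivatives are $O(e^{-|\zeta|})$, and it extends smoothly by zero across $\eta=\infty$.

The extended operator has square zero by continuity. By the Koszul–Malgrange theorem, $\mathcal F$ is a holomorphic bundle.

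Near a point $(\xi,0)$ with $\xi\ne0$, its holomorphic frames have the form $Eh$, with $h$ smooth and invertible. By (b), a holomorphic section defined for $s\neq0$ near such a point extends to $\mathcal F$ exactly when it is bounded in $|\cdot|_y$ for each fixed $y$.

**(d) Descent.** The group $\mathbb Z/M$ acts on $Y$ by rotating $\xi$. Where $\eta\ne\infty$, lift this action to $\mathcal F$ trivially on $\mathbb C^2$. The boundedness criterion shows that the lift extends holomorphically across $\{\eta=\infty,\ \xi\neq0\}$. Hartogs' theorem extends it across the one remaining point.

The map $\pi:Y\to U_x\times\Delta$ is proper. By Grauert's direct image theorem, $(\pi_*\mathcal F)^{\mathbb Z/M}$ is coherent. It equals $\mathcal V$ where $s\neq0$, and it is locally free away from $(x,0)$. Its double dual is reflexive on a smooth surface, hence locally free. It is free because $U_x\times\Delta$ is a bidisc.

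Take a frame of the double dual. Its determinant is holomorphic and nonzero away from $(x,0)$, hence everywhere. Normalize the determinant to 1, and call the resulting frame $F_x$.

For $\xi\neq0$ we have $F_x=Eh$, with $h$ smooth and invertible across $s=0$. This gives (i). The estimates of (c) also give
$$tE^{-1}\partial_zE\,dz\longrightarrow\sigma_3\,dz^{n/2}\qquad(s\to0).$$
So at each fixed $z\neq0$, $t$ times the connection matrix in the frame $F_x$ converges to a conjugate of $\sigma_3\sqrt Q$. The observation on Laurent coefficients gives (ii). ∎

### Step 6. Gluing

By Proposition 10(i), goodness passes along the chains of Step 1. So every centre is good.

The transition matrices $F_x^{-1}F_{x'}$ have determinant 1 and are bounded at each fixed point other than $x$ and $x'$. They therefore extend holomorphically to $s=0$. This extends $\mathcal V$ to a holomorphic $\mathrm{SL}(2,\mathbb C)$-bundle $\mathcal E$ on $X\times\Delta$.

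Sections of $\mathcal E$ are characterized by boundedness in the norms $|\cdot|_y$ at points $y$ that are not centres. These norms depend only on $\lambda$. Hence the rotation $s\mapsto e^{2\pi i/N}s$ acts on $\mathcal E$, preserving the connection and the volume form. Let $A$ be its action on $\mathcal E_0=\mathcal E|_{s=0}$.

Patch local trivializations with a partition of unity on $X$, and average over $\mathbb Z/N$. This gives an equivariant map $\mathcal E\to\mathcal E_0\times\Delta$ that is smooth on $X$, holomorphic in $s$, and the identity at $s=0$. It is invertible for small $s$, and we normalize its determinant to 1.

We obtain connections on $\mathcal E_0$ with leading term $-t^{-1}\varphi$. Here $\varphi$ is a trace-free $(1,0)$-form with $\det\varphi=-Q$. Rotating $s$ conjugates these connections by $A$ and sends $t$ to $-t$. Thus $A\varphi A^{-1}=-\varphi$.

It follows that $\operatorname{tr}A=0$ away from $Z$, and hence everywhere. So $A$ has eigenvalues $\pm i$, and $\mathcal E_0$ splits into eigenbundles $L\oplus L^{-1}$.

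The diagonal part of the connection is invariant under the rotation and has a pole of order at most $N/2$ in $s$. It is therefore holomorphic in $\lambda$. The off-diagonal part changes sign, so it is $t^{-1}$ times a holomorphic function of $\lambda$. This is a normal family with $ab=Q$, and Theorem 4 is proved. ∎

## 5. Proofs of Theorem 1 and the corollaries

*Proof of Theorem 1.* Conditions (A) and (B) are necessary by Proposition 8. Condition (C) is necessary because (1) is unitary on $S^1$.

Conversely, assume (A), (B) and (C). Theorem 4 and Proposition 9 give a normal family with $L=S^{-1}$ and $a$ nowhere zero. Undo the rescaling of the off-diagonal entries described in §1.3. We obtain connections $\tilde\nabla^\lambda$ near $\lambda=0$ with character $\chi$. They have a simple pole with residue $\left(\begin{smallmatrix}0&a\\0&0\end{smallmatrix}\right)$, and their lower left entry is $b+O(\lambda)$.

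The rest is the loop group argument of [He1, HHS1]. We include it to keep track of the type and of the finiteness claim.

*Unitarization.* By Lemma 7, $\chi$ is the character of a holomorphic family $\rho_\lambda$ on $\mathbb C^*$.

The ring of trace functions is finitely generated. Also, every irreducible representation has an irreducible two-generator subgroup, that is, a pair with $\chi([\alpha,\beta])\ne2$ [CS, §§1.4–1.5]. By Hilbert's basis theorem, finitely many pairs $(\alpha,\beta)$ suffice to detect irreducibility. We use (C) only for generators of the trace ring and for these elements $\alpha$ and $[\alpha,\beta]$.

The character is real on $S^1$. So $\rho^\sharp_\lambda=(\rho_{1/\bar\lambda}^{\,*})^{-1}$ has the same character as $\rho_\lambda$. By generic irreducibility, the linear equations $H\rho=\rho^\sharp H$ have a nonzero meromorphic solution $H$. The function $H^\dagger(\lambda)=H(1/\bar\lambda)^*$ is also a solution. Replacing $H$ by $H+H^\dagger$ or by $iH$, we may assume that $H$ is Hermitian on $S^1$.

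For all but finitely many $\lambda\in S^1$, the representation is irreducible and $H$ is a nondegenerate invariant form. This form is definite. Otherwise $\rho_\lambda$ would be conjugate into $\mathrm{SL}(2,\mathbb R)$. In that group $|\operatorname{tr}\alpha|\le2$ implies $\operatorname{tr}[\alpha,\beta]\ge2$. Condition (C) would then force $\chi_\lambda([\alpha,\beta])=2$ for all our pairs, contradicting irreducibility.

Divide $H$ by its upper left entry. Then $\det H\geq0$ on $S^1$, so its zeros and poles there have even order. Hence $\det H=|f|^2$ on $S^1$ for some $f$ that is meromorphic near $S^1$. Put
$$G=\begin{pmatrix}1&H_{12}\\0&f\end{pmatrix},\qquad\rho'=G\rho G^{-1}.$$
On $S^1$ we have $H=G^*G$. So $\rho'$ is unitary there, and being bounded it has no poles on $S^1$.

*Reconstruction.* For small $\delta$, glue the following three families of flat bundles:

* $\tilde\nabla^\lambda$ on $|\lambda|<\delta$;
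* $\rho_\lambda$ on $\delta/2<|\lambda|<1-\delta$;
* $\rho'_\lambda$ on $1-2\delta<|\lambda|<1+\delta$.

On the first overlap the representations are irreducible. Their intertwiners form a holomorphic line bundle on an annulus, which is trivial. On the second overlap use $G$.

The result is a bundle on $X\times\{|\lambda|<1+\delta\}$, holomorphic in $\lambda$. Over $X\times S^1$ it has a Hermitian metric that is parallel along $X$.

By the Birkhoff and Iwasawa factorizations [PS, Chapter 8], its restriction to $\{x\}\times\{|\lambda|\leq1\}$ has a holomorphic frame that is orthonormal on $S^1$. This frame is unique up to a constant unitary matrix, and locally it can be chosen smoothly in $x$.

These frames define a Hermitian bundle on $X$ with a family of flat connections. The family has a simple pole at $0$ and is unitary on $S^1$. Comparing Fourier coefficients shows that it has the form (1). The induced connection on the determinant is independent of $\lambda$ and has trivial monodromy.

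Near $0$ this family differs from $\tilde\nabla^\lambda$ by a gauge transformation that is holomorphic and invertible at $0$. Apart from a $\lambda$-independent isomorphism, such a transformation preserves the residue $\Phi$ and changes the constant term by a commutator with $\Phi$. That commutator has type $(1,0)$ and has zero lower left entry. Thus $\Phi$ is nowhere zero and nilpotent, and the type is $(Q,S)$. ∎

*Proof of Corollary 2.* For $P\in\mathrm{SU}(2)$ we have $2-\operatorname{tr}P=\frac12\|P-1\|^2$ in the Frobenius norm. So the first condition says that the monodromy is trivial at $\lambda_1$ and $\lambda_2$. The second says that it is $1+O((\lambda-1)^2)$. These are the standard closing conditions in $S^3$ and in $\mathbb R^3$ [Bo, Hi]. ∎

*Proof of Corollary 3.* Fix $\gamma\neq1$. A closed geodesic in its class is $\lambda$-transverse for all but finitely many $\lambda\in S^1$. The constant in (B) is nonzero, so for those $\lambda$
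$$h_\lambda(\gamma)=\lim_{r\downarrow0}\sqrt r\,\log|\chi_{r\lambda}(\gamma)|.$$
By continuity, $\chi$ determines $h_1$ and $h_{-1}$. These are the intersection numbers with the vertical and horizontal measured foliations of $Q$. The two foliations determine the marked pair $(X,Q)$ [GM, Theorem 3.1].

Proposition 9 then determines $S$. The interchange of summands cannot occur, because $b$ has zeros. ∎
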